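\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}

\title{Analytic minimal flows on hyperbolic torus bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the mapping torus of any hyperbolic automorphism of the $2$-torus
with a positive eigenvalue carries a real-analytic vector field all of whose
orbits are dense. As far as we know, these are the first minimal flows of class
$C^2$ on closed $3$-manifolds that are not Seifert fibred. The field is tangent
to a weak foliation of the suspension Anosov flow, it is attracted by one page of
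an open book, and it is repelled by the opposite page. We prove that it is minimal
as soon as it satisfies finitely many equations along the binding, and that these
equations have analytic solutions.
\end{abstract}

\noindent
A flow is \emph{minimal} if all its orbits are dense. The problem of deciding
which closed manifolds carry such a flow goes back at least to
Gottschalk~\cite{Go}, and in dimension $3$ the stock of smooth examples is very
small. It consists of flows on the torus and on nilmanifolds~\cite{AGH},
suspensions of minimal surface diffeomorphisms, flows obtained from torus actions
by the method of Fathi and Herman~\cite{FH}, and horocycle flows~\cite{Hed} with
their deformations~\cite{As}. All of these live on Seifert manifolds. On other
manifolds one has the strong unstable foliations of mixing Anosov flows, which
are minimal by Plante~\cite{Pl}. In general these are only H\"older continuous.
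They are $C^1$ for contact Anosov flows, such as those of~\cite{FoH}, but at
class $C^2$ one meets the rigidity theory of Anosov foliations~\cite{HK}.

In this paper we solve the existence problem, in the strongest regularity class,
for the mapping torus $M$ of a hyperbolic matrix $A\in{\rm GL}(2,\Z)$ with a
positive eigenvalue, in particular for every $A\in{\rm SL}(2,\Z)$ of trace greater
than $2$. We prove that \emph{$M$ carries a real-analytic minimal flow}
(Theorem~\ref{main:thm}). These manifolds have Sol geometry and admit no circle
action, and their algebraic horocycle flows leave each torus fibre invariant.

The analytic mechanism we use comes from the theory of quasi-periodically forced
circle maps. There, Herman~\cite{Her} found attracting and repelling invariant
graphs that are pinched together, Young~\cite{Yo} controlled such graphs by an
induction on the returns of finitely many critical points, in the manner of
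Benedicks and Carleson~\cite{BC}, and Bjerkl\"ov~\cite{Bj} and J\"ager~\cite{Ja}
deduced minimality from this control. A minimal flow on $M$ has no cross-section,
and there is no rotation to serve as a base. We replace the rotation by a
pseudo-Anosov foliation on a Birkhoff section in the sense of Fried~\cite{Fr}.
The critical points then lie on the boundary of the section, and the arithmetic
of $A$ makes their returns slow. Instead of excluding parameters we solve one
equation for each critical point, asking for an orbit that comes in along an
attracting curve and leaves along a repelling one (a \emph{canard}, in the
language of~\cite{BCDD}).

\section{Torus bundles, open books, and tracks}

This section contains no dynamics besides that of $A$. We fix coordinates on $M$,
we construct an open book, and we study the curves that a weak foliation cuts on
its pages.

\subsection{Coordinates}
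Inverting $A$ does not change $M$, so we assume that the eigenvalues are $e^h>1$
and $\pm e^{-h}$, with corresponding linear coordinates $x$ and $s$. Then
$M=\Gamma\backslash\R^3$, where $\Gamma$ is generated by a lattice of translations
of the $(x,s)$-plane and by $(x,s,z)\mapsto(e^hx,\pm e^{-h}s,z+h)$. We set
$$U=e^z\partial_x,\qquad S=e^{-z}\partial_s,\qquad Y=\partial_z,$$
and we use the metric for which these fields are orthonormal. The fields $U$ and
$Y$ descend to $M$, and $S$ does so up to sign. We will freely change coordinates
by the maps $(x,s,z)\mapsto(e^cx+a,\pm e^{-c}s+b,z+c)$, which preserve $U$, $Y$
and the metric. We call $z$ the \emph{height}, and the planes $s={\rm const}$ the
\emph{leaves}.

\subsection{The open book}\label{book:subsec}
A closed orbit of $Y$ coming from a periodic point of $A$ of even least period
$p$ has trivial normal bundle. Once co-oriented it defines a class in
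$H^2(M;\Z)$, and the number of classes arising for a given $p$ is bounded
independently of $p$. Indeed, this group is finite if $M$ is non-orientable, and
otherwise it is the sum of $\Z$ and a finite group, the first component of our
class being $\pm p$. The number of orbits tends to infinity with $p$, so we can
find two distinct co-oriented ones whose classes add up to $0$. Let $L$ be their
union. There is then a smooth map $\Theta_0:M\setminus L\to\R/\Z$ having degree
$\pm1$ on both meridians.

We call \emph{axes} the vertical lines in $\R^3$ covering $L$. Their coordinates
$(x_\omega,s_\omega)$ belong to a lattice commensurable with the given one, on
which $xs$ is proportional to an integral quadratic form that does not represent
$0$. So there is $c_0>0$ such that:
\begin{itemize}
\item[(\textbf{B1})] For distinct axes one has
$|x_\omega-x_{\omega'}|\cdot|s_\omega-s_{\omega'}|\geq c_0$.
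\end{itemize}
To an axis $\omega$ we attach the functions
$$\xi=e^{-z}(x-x_\omega),\qquad\sigma=\pm e^z(s-s_\omega),\qquad
r=\sqrt{\xi^2+\sigma^2}.$$
For small $r_0\leq1$ the tubes $\{r\leq r_0\}$ are disjoint. Setting $r=r_0$
outside them we get a continuous function on $M$ with zero set $L$. After a
homotopy of $\Theta_0$, and with the appropriate sign in $\sigma$, for every
integer $N$ the map $\Theta=\Theta_0+Nz/h$ satisfies:
\begin{itemize}
\item[(\textbf{B2})] On each tube
$\Theta=-\frac1{2\pi}\arg(\xi+i\sigma)+\kappa z+\kappa'$, with constants
$\kappa,\kappa'$ depending on the tube.
\end{itemize}
In the coordinates $(\xi,\sigma,z)$ we have $U=\partial_\xi$,
$S=\pm\partial_\sigma$ and $Y=\partial_z-\xi\partial_\xi+\sigma\partial_\sigma$.
Therefore an iterated derivative of $\Theta$ along $U,S,Y$ is $O(r^{-j})$, where
$j$ counts the occurrences of $U$ and $S$. On a tube,
\begin{equation}\label{UTheta:eq}
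U\Theta=\frac{\sigma}{2\pi r^2},\qquad
\partial_x\Theta=\frac1{2\pi}\cdot\frac{b}{(x-x_\omega)^2+b^2}
\quad\text{with } b=e^z\sigma .
\end{equation}
It follows that there is $C_0\geq10$, independent of $N$, bounding both
$|Y\Theta_0|$ and the integral $\int|\partial_x\Theta|\,dx$ along any graph $z(x)$
in a leaf such that $\int e^{-z}dx\leq4$ and $z$ oscillates by at most $1$. We
take $C_0$ to bound also $\int|\partial_s\Theta|\,ds$ along the segments of orbits
of $S$ of length at most $4$. We now fix $N$ so large that:
\begin{itemize}
\item[(\textbf{B3})] $10^4C_0\leq\inf Y\Theta$ and $\sup Y\Theta\leq2\inf Y\Theta$.
\end{itemize}
We will often use the following consequence. If a path consists of a segment of
length at most $4$ tangent to $U$ or $S$ and a vertical segment, then
\begin{equation}\label{short:eq}
|\Delta z|\leq10^{-4}\,(1+|\Delta\Theta|)
\end{equation}
between its ends.

\subsection{Tracks}
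By (B1) a leaf contains at most one axis, and $\Theta$ lifts to a real function on
each component of the rest of the leaf. We need some vocabulary:
\begin{itemize}
\item A \emph{track} is a level curve of this function at a level in $\frac12\Z$.
It is \emph{attracting} if the level is an integer and \emph{repelling} otherwise.
It is a graph $z(x)$ over a line or a half-line, which we orient from left to
right. Lengths and distances along it are measured by $e^{-z}dx$;
\item A \emph{cross-track} is defined in the same way in a plane $x={\rm const}$,
with length element $e^zds$;
\item The \emph{depth} of a track at an axis $\omega$ is the value of $|\sigma|$
at the point of the track where $x=x_\omega$. It is $0$ if the track ends on
$\omega$.
\end{itemize}

\begin{prop}\label{separation:prop}
Along an arc of track of length $T$ the height changes by at most
$10^{-3}\log(2+T)$. Moreover, for all small enough $d$, two points of a track where
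it has depth at most $d$ at distinct axes are at distance at least $d^{-1/2}$.
\end{prop}

\begin{proof}
Let $(x,z)$ be an end of the arc and $(x',z')$ another point of it, and let
$H=\log^+(e^{-z}|x'-x|)$. Go from $(x,z)$ up by $H$, then along $U$ for a length at
most $1$, then down to $(x',z)$. Along this path $\Theta$ changes as $\Theta_0$
does, hence by at most $C_0(2H+1)$. So $|z'-z|\leq10^{-4}(2H+1)$. If $D$ is the
maximum of $|z'-z|$ on the arc then $H\leq\log^+T+D$, and the first assertion
follows. If the two points of the second assertion are at distance $T$, then (B1)
and the first assertion give $c_0\leq2dT(2+T)^{0.002}$. For small $d$ this is
incompatible with $T<d^{-1/2}$.
\end{proof}

\begin{prop}\label{crossing:prop}
A half of an attracting track that does not end on an axis projects to a dense
subset of the page $\Sigma=\Theta^{-1}(0)\subset M$. There is $C_1$ such that, for
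$\rho\leq1$, every attracting arc of track of length $C_1\rho^{-2}$ meets in $M$
every attracting arc of cross-track of length $\rho$. The same holds for repelling
arcs and the page $\Theta^{-1}(1/2)$.
\end{prop}

\begin{proof}
The flow of $Y/Y\Theta$ shows that $\Theta$ is a fibration, and $\Sigma$ is
connected because a meridian has degree $\pm1$. By (B2) and (B3), the surface
$\Sigma\cup L$ is a Birkhoff section of the Anosov flow of $Y$, and it is a
helicoid near $L$. By Fried~\cite{Fr}, collapsing the boundary circles of such a
section turns the first return map into a pseudo-Anosov homeomorphism, whose
invariant foliations are the traces of the weak foliations. Here these traces are
the tracks and the cross-tracks. (If $M$ is non-orientable we apply this to its
orientation cover.) Every half-leaf of a pseudo-Anosov foliation that does not end
at a singularity is dense~\cite[Expos\'e~9]{FLP}, whence the first assertion.

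We claim that for some $R_0$ any two arcs of the two kinds meet if both have
length at least $R_0$. Otherwise we have disjoint arcs $a_n$ and $b_n$ with lengths
tending to infinity. At bounded distance from their midpoints they contain points
where $r=r_0$, which we can assume to converge to $a,b\in\Sigma$. One half of the
track through $a$ is dense, so it crosses a short arc of cross-track centred at
$b$. Then $a_n$ meets $b_n$ for large $n$, and the claim is proved.

Raising each point of $\Sigma$ vertically until $\Theta$ has increased by an
integer $n$ is a homeomorphism of $\Sigma$. Let $\mu=\exp(n/\sup Y\Theta)$. By
(B3), lengths of cross-tracks are multiplied by at least $\mu$, and lengths of
tracks by at least $\mu^{-2}$. We conclude by taking the least $n\geq0$ with
$\mu\rho\geq R_0$.
\end{proof}

\section{Balanced fields and\\ orbits that follow tracks}

We now define our vector fields. We single out finitely many equations, show that
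they have analytic solutions, and prove that they force orbits to stay close to
tracks.

\subsection{The vector fields}
Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$
on $[\frac12,\infty)$. For a small $\eps>0$ let $\chi=\chi_0(r/\eps)$. For a smooth
function $g$ on $M$ with $\|g\|_{C^1}\leq\sqrt\eps$ we define
$$X=U+(f_0+g)\,Y,\qquad f_0=-(1-\chi)\,\frac{U\Theta+\sin2\pi\Theta}{Y\Theta}.$$
This is a smooth nowhere-zero field on $M$, and off $L$ it satisfies
\begin{equation}\label{XTheta:eq}
X\Theta=\chi\,U\Theta-(1-\chi)\sin2\pi\Theta+g\,Y\Theta .
\end{equation}
\emph{From now on $C$ and $c$ denote positive constants independent of $\eps$ and
$g$, and $\eps$ is taken small enough in terms of them.} By
Subsection~\ref{book:subsec},
\begin{equation}\label{bounds:eq}
|X\Theta|+|YX\Theta|\leq C\Big(1+{\bf 1}_{\{r\leq\eps\}}\frac{|\sigma|}{r^2}\Big),
\qquad|SX\Theta|\leq\frac C{r^2}.
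\end{equation}

In $\R^3$ the orbits of $X$ are graphs over intervals of the variable $x$, and
each lies in a leaf. Orbits in one leaf do not cross, so an orbit lying between two
others extends as far as both do. If $I$ is an arc of track in the leaf of an
orbit, the \emph{deviation} of the orbit from $I$ at a given $x$ is the difference
of the values of the lifted $\Theta$. We also make the following definitions:
\begin{itemize}
\item A \emph{pass} of a track is a point where it has depth $d\leq\eps$ at some
axis. Its \emph{shadow} is the set of points of the track within distance
$\ell(d)=\log^2(1/d)$. An end on an axis counts as a pass with infinite shadow;
\item A compact arc $I$ of track is \emph{free} if no pass lies within distance
$\frac12$ of it. It is \emph{clean} if it contains the shadow of every pass within
distance $\frac12$ of it;
\item The function $\beta_I$ on $I$ equals $\frac18$ outside the shadows of the
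passes of $I$. Elsewhere it is the largest value of $\frac12\log\ell(d)$ over the
passes of $I$ whose shadow contains the point;
\item An orbit \emph{follows} $I$ if it is defined over the whole of $I$ and its
deviation is at most $\beta_I$ in absolute value.
\end{itemize}

\begin{lemma}\label{free:lem}
\begin{enumerate}
\item[(i)] In time $4$ the height of an orbit changes by at most $10^{-3}$.
\item[(ii)] Over a free attracting arc, the bounds $\frac18$ and $\frac38$ on the
absolute deviation persist towards the right, and the second implies the first
after a length $\frac12$. The same holds towards the left over a free repelling
arc.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|Xz|\leq(|U\Theta|+1)/Y\Theta+|g|$, so (i) follows from the choice of
$C_0$ and (B3). For (ii), let $u$ be the deviation. If $\chi$ were non-zero at a
point with $|u|\leq1$, then by (\ref{short:eq}) the track would have a pass within
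distance $\eps$. So for $|u|\leq1$ the derivative of $u$ with respect to length is
$-a\sin2\pi u+O(\sqrt\eps)$, with $0.99\leq a\leq1.01$. This has the sign of $-u$
and absolute value at least $0.6$ when $\frac18\leq|u|\leq\frac38$. The repelling
case is the same.
\end{proof}

\subsection{Critical points and good times}
A \emph{critical point} is a point $P$ of an axis where an attracting track
arrives from the left. There are finitely many of them modulo $\Gamma$. When
dealing with $P$ we choose coordinates in which $P$ is the origin and
$\sigma=e^zs$. By (B2) a repelling track leaves $P$ towards the right. The two
tracks form the \emph{critical curve} $z=\zeta(x)$ of $P$, with $\zeta=0$ near $0$.
We replace $x$ by the signed length $t$ along this curve, which we call
\emph{time}. The parameter of the flow of $X$ will be called \emph{flow time}.

The \emph{window} of $P$ is the set of pairs $(t,s)$ with $|s|\leq2\eps$ and
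$0<|t|\leq|s|^{-1/10}$. Here and below negative powers of $0$ are infinite. By
(B1) and Proposition~\ref{separation:prop}, every other axis $\omega$ whose time is
at most $|s|^{-1/10}$ in absolute value satisfies
\begin{equation}\label{far:eq}
|s_\omega|\geq c_0/|x_\omega|>1000\,|s| .
\end{equation}
So over each half of the window $\Theta$ has a lift $u$ vanishing on the critical
curve, and $(t,s,u)$ are coordinates. By (\ref{short:eq}) we have
$|z-\zeta|\leq10^{-4}(1+|u|)$. The orbits of $X$ are the solutions of
$$du/dt=F(t,s,u),\qquad F=e^{\zeta-z}\,X\Theta .$$
By (B2), in a leaf $s\neq0$ the attracting track given by $u=0$ for $t<0$ continues
as $u=-\frac12\sgn s$ for $t>0$. Conversely, moving along a cross-track, we see
that each pass of depth $d>0$ of an attracting track arises in this way from a
critical point $P$, with $0.99d\leq|s|\leq1.01d$. We then speak of a pass \emph{at
$P$ with offset $s$}.

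Consider now the points of the critical curve, other than $P$, where it has depth
$d\leq2\eps$ at some axis. To each we attach the \emph{bad interval} of radius
$2\ell(d)$ centred at it. A time is \emph{good} if it lies in no bad interval. We
set $W(t)=\frac18$ if $t$ is good. Otherwise $W(t)$ is the largest $\log\ell(d)$
over the bad intervals containing $t$.

Finally, let $|s|\leq2\eps$ and let $\gamma$ be the part with $t>0$, or the part
with $t<0$, of one of the tracks $u=0,\pm\frac12$ of the leaf $s$. We call a pass of
$\gamma$ \emph{moderate} (for $P$) if its depth is at least $\exp(-|s|^{-1/30})$.

\begin{lemma}\label{good:lem}
\begin{enumerate}
\item[(i)] Times with $|t|\leq\eps^{-1/3}$ are good, and $W(t)\leq2\log\log(4t^2)$
at bad times.
\item[(ii)] The sum of $\ell(d)^2$ over the bad intervals meeting $[-T,T]$ is at
most $\eps^{1/3}T$. In particular $[T,2T]$ and $[-2T,-T]$ contain good times.
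\item[(iii)] The passes of $\gamma$ over the window are moderate. If a time $t$ on
$\gamma$ with $|t|\leq|s|^{-1/15}$ is within $2$ of the shadow of a moderate pass of
depth $d$, then $t$ is bad and $W(t)\geq\frac12\log\ell(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{separation:prop} the centre $t_0$ of a bad interval satisfies
$|t_0|\geq d^{-1/2}\geq4\ell(d)$. So $|t_0|\leq2|t|$ for all $t$ in the interval,
which gives (i). By the same proposition, at most $4T\sqrt\delta$ bad intervals
with $d\leq\delta$ meet $[-T,T]$. The sum in (ii) is therefore at most
$CT\sum_{j\geq0}(2^{-j}\eps)^{1/2}\log^4(2^j/\eps)\leq\eps^{1/3}T$.

Over the window, lengths on $\gamma$ and on the critical curve agree up to a factor
$1.01$, and by (\ref{far:eq}) so do depths. Hence a pass of $\gamma$ at a time $t_0$
of the window has depth at least $0.99\,t_0^{-2}$, and it is moderate. Its shadow,
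enlarged by $2$, lies in the bad interval due to the same axis, and the inequality
for $W$ follows. Finally, the shadow of a moderate pass has radius at most
$|s|^{-1/15}$, so it can come within $2$ of $t$ only if the pass lies over the
window.
\end{proof}

We will use (iii) in the following way. If an arc $I$ of $\gamma$ has only moderate
passes, then in the range $|t|\leq|s|^{-1/15}$ we have $\beta_I\leq W$, and the
shadows of these passes stay $2$ away from the good times. In particular, an arc of
$\gamma$ in the range $0.9\leq|t|\leq|s|^{-1/15}$ is clean if both its ends are
within $1$ of good times.

\subsection{Orbits near a critical curve}
The next result says that an orbit staying near the left half of a critical curve
forgets its initial position.

\begin{prop}\label{stable:prop}
For each critical point there is a number $\alpha^-$, depending continuously on $g$,
with the following property. Suppose that an orbit in the leaf $s$ satisfies
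$|u|\leq W$ on $[-m,-1]$ and $|u(-m)|\leq\frac18$, where $|s|\leq 2\eps$ and
$1\leq m\leq|s|^{-1/15}$. Then
$$|u(-1)-\alpha^-|\leq C\,(e^{-m/2}+|s|).$$
For two such orbits, in leaves $s$ and $s'$, the values of $u(-1)$ differ by at most
$C(e^{-m/2}+|s-s'|)$. The same holds on $[1,m]$ for the value $u(1)$, with a number
$\alpha^+$ and the hypothesis $|u(m)|\leq\frac18$.
\end{prop}

\begin{proof}
We treat $t\leq-1$, the other case being symmetric. Let $\bar u$ be the point of
$[-W(t),W(t)]$ nearest to $u$, and put $G(t,s,u)=F(t,s,\bar u)-(u-\bar u)$. The
orbits in the statement solve $du/dt=G$. We estimate the derivatives of $G$ for
$1\leq|t|\leq|s|^{-1/15}$.

Let $|u|\leq W(t)$. Then $e^{|z|}\leq C|t|^{0.01}$. If the point lies in the tube of
an axis $\omega$ other than that of $P$, then $|x_\omega|\leq C|t|^{1.01}$, so
$|s_\omega|\geq c|t|^{-1.01}\geq2|s|$ and $|\sigma|\geq ct^{-2}$. For the axis of $P$
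we have $|\xi|\geq c$. So $r\geq ct^{-2}$ in all cases. Differentiation in $s$ at
fixed $(t,u)$ is the operator $e^z\big(S-(S\Theta/Y\Theta)Y\big)$, so
(\ref{bounds:eq}) gives
\begin{equation}\label{Gs:eq}
|\partial_sG|\leq Ce^\zeta r^{-2}\leq C|t|^5 .
\end{equation}

At a good time, for $|u|\leq\frac18$, we have $\chi=0$ by
Lemma~\ref{good:lem}(iii). Thus $F=e^{\zeta-z}(-\sin2\pi u+gY\Theta)$. Since
$\partial_u=Y/Y\Theta$, we get $\partial_uG\leq-1$ for all $u$.

Consider next a bad interval, with $\ell=\ell(d)$, and let $|u|\leq\log\ell$. Then
$e^{|z-\zeta|}\leq E$, where $E=2\ell^{0.0001}$. Replacing the height $z$ by $\zeta$
changes $|\sigma|/(\xi^2+\sigma^2)$ by a factor at most $E^3$. On a unit interval of
time at most $CE^2$ axes contribute to (\ref{bounds:eq}). For each of them the
integral of $|\sigma|/(\xi^2+\sigma^2)$ at height $\zeta$ is at most $C$, as in
(\ref{UTheta:eq}). So the integral of $\sup_{|u|\leq\log\ell}|\partial_uF|$ is at
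most $CE^6$ on a unit interval, and at most $C\ell^2$ on the bad interval. With
Lemma~\ref{good:lem}(i,ii) we obtain
\begin{equation}\label{Gu:eq}
\int_t^{-1}\sup_u\partial_uG\ \leq\ -\tfrac12(|t|-1).
\end{equation}
By Gronwall's inequality, (\ref{Gs:eq}) and (\ref{Gu:eq}), two solutions of
$du/dt=G$ with parameters $s$ and $s'$ satisfy
\begin{equation}\label{gronwall:eq}
|u(-1)-u'(-1)|\leq Ce^{-m/2}|u(-m)-u'(-m)|+C|s-s'| .
\end{equation}
Let $u_m$ be the solution with $s=0$ and $u_m(-m)=0$. The integral of $|G(t,0,0)|$
on a unit interval is at most $C$. So (\ref{Gu:eq}) also gives
$|u_{m'}(-1)-u_m(-1)|\leq Ce^{-m/2}$ for $m'\geq m$. We define
$\alpha^-=\lim u_m(-1)$. The limit is uniform in $g$, hence continuous, and
(\ref{gronwall:eq}) implies the rest.
\end{proof}

Taking $s=0$ and $m=\eps^{-1/3}$, and using Lemma~\ref{free:lem}(ii), we see that
$|\alpha^\pm|\leq\frac14$. We have just found that on either side of the axis the
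dependence on $s$ has size $O(1)$. Across the axis it is much stronger, and it has a
sign:

\begin{prop}\label{pass:prop}
For $|s|\leq2\eps$ and $|y|\leq\frac14$, the orbit with $u(-1)=y$ reaches time $1$.
Its value $\psi_s(y)=u(1)$ satisfies
$$|\psi_s(y)|\leq\tfrac58,\qquad|\psi_0(y)-\psi_0(y')|\leq C|y-y'|,\qquad
(\sgn s)\big(\psi_0(y)-\psi_s(y)\big)\geq\frac{c\,|s|}\eps .$$
If $s\neq0$, its absolute deviation on $[-1,1]$ from the incoming track $u=0$ is at
most $2$.
\end{prop}

\begin{proof}
On $[-1,-\eps]$ and on $[\eps,1]$, for $|u|\leq1$, we have $\chi=0$ and
$r\geq c|t|$. So there $|\partial_uF|\leq C$ and $|\partial_sF|\leq C/|t|$. The two
transition maps have $u$-derivative between $c$ and $C$, and $s$-derivative at most
$C\log(1/\eps)$ in absolute value. They also behave as in Lemma~\ref{free:lem}(ii).
In particular $|u(-\eps)|\leq\frac18$, and $|u(\eps)|\leq\frac78$ implies
$|u(1)|\leq\frac58$.

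On $[-\eps,\eps]$ we have $t=x$, and we put $x=\eps x'$ and $s=\eps s'$. As functions
of $(x',s',z)$, both $\Theta$ and $\chi$ are independent of $\eps$, and the equation
of the orbits is
$$\frac{dz}{dx'}=-(1-\chi)\frac{\partial_{x'}\Theta}{\partial_z\Theta}
+\eps e^{-z}\Big(g-(1-\chi)\frac{\sin2\pi\Theta}{\partial_z\Theta}\Big).$$
The last term is $O(\eps)$ in the $C^1$ norm. So the transition map
$u(-\eps)\mapsto u(\eps)$ is $O(\eps)$-close, in the $C^1$ norm with respect to
$(s',u)$, to the map $\Psi(s',u)$ obtained by deleting this term. The map $\Psi$ is
smooth and independent of $\eps$, and $\Psi(0,u)=u$. For $0<s'\leq2$ we have
$$\Psi(s',u)=u-\tfrac12+\eta,\qquad
\eta=\frac1{2\pi}\int_{-1}^1\chi\,\frac{b}{x'^2+b^2}\,dx'\geq0,\qquad b=e^{2z}s'.$$
Let $b_0$ be the value of $b$ at $x'=0$. The height changes by at most $10^{-3}$, so
the integrand is at most $1.01\,b_0/(x'^2+b_0^2)$. If $s'\geq\frac18$ we get
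$$\pi(\tfrac12-\eta)\geq\arctan b_0-0.01\,\pi/2\geq0.1 .$$
If $s'\leq\frac18$, then for $|x'|\leq\frac18$ we have $\chi=1$, the height is
constant, and the factor $1.01$ is not needed. Hence
$$\pi(\tfrac12-\eta)\geq\arctan b_0-0.01\arctan8b_0\geq0.9\arctan b_0 .$$
In both cases $cs'\leq\Psi(0,u)-\Psi(s',u)\leq\frac12$. For $s'<0$ the signs are
reversed. Composing the three transition maps gives all the assertions, since
$C\log(1/\eps)$ is negligible in comparison with $c/\eps$.
\end{proof}

\subsection{Balanced fields}
We say that $X$ is \emph{balanced} if $\psi_0(\alpha^-)=\alpha^+$ at every critical
point. This is a finite system of equations on $g$.

\begin{prop}\label{balanced:prop}
There exists a real-analytic balanced field.
\end{prop}

\begin{proof}
Let $P_1,\ldots,P_k$ be the critical points in $M$, and let $D_j(g)$ be the value of
$\psi_0(\alpha^-)-\alpha^+$ at $P_j$. Choose smooth functions $\eta_j\geq0$ on $L$,
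independent of $\eps$, with $\eta_j=1$ near $P_j$ and $\eta_j=0$ near the other
critical points. View them as functions of the height on the tubes, and set
$g_j=\eps^2\chi_0(2r/\eps)\,\eta_j$. For $a\in[-1,1]^k$ the function
$g=\sum a_jg_j$ has $C^1$ norm at most $C\eps$, and it is supported where $\chi=1$.

For such a $g$, the curve $u=0$ in the leaf $s=0$ is an orbit for
$\eps/4\leq|t|\leq\eps^{-1/3}$. Proposition~\ref{stable:prop} then gives
$|\alpha^\pm|\leq C\exp(-\eps^{-1/3}/2)$. Suppose $a_j=\pm1$, and consider the orbit
with $u(-1)=0$ in the leaf of $P_j$. For $|t|\leq\eps/4$ we have $X=U+gY$, so $\pm u$
grows to at least $c\eps^3$. It keeps growing up to time $1$, because the critical
curve is repelling there. Hence $\pm D_j(g)>0$ on the face $a_j=\pm1$ of the cube.

Analytic functions are $C^1$-dense on $M$: one can use finite sums of eigenfunctions
of the Laplacian. Let $\hat f_0$ and $\hat g_j$ be analytic and very close to $f_0$
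and $g_j$, and put $g^a=\hat f_0-f_0+\sum a_j\hat g_j$. By continuity and compactness
we still have $\|g^a\|_{C^1}\leq\sqrt\eps$, and $\pm D_j(g^a)>0$ when $a_j=\pm1$. The
Poincar\'e--Miranda theorem gives an $a$ at which all the $D_j(g^a)$ vanish, and
$f_0+g^a$ is analytic.
\end{proof}

\begin{rem}\label{reverse:rem}
Replacing $x,\sigma,\Theta,g,X$ by $-x,-\sigma,\Theta+\frac12,-g,-X$ gives a setting
of exactly the same kind, with the same critical points and with attracting and
repelling tracks interchanged. A balanced field remains balanced, since the condition
says that one orbit has $u(-1)=\alpha^-$ and $u(1)=\alpha^+$. We refer to this
operation as \emph{reversing time}.
\end{rem}

\subsection{Following clean arcs}
From now on $X$ is balanced. Our goal in this subsection is the following:

\begin{thm}\label{follow:thm}
An orbit whose absolute deviation from a clean attracting arc is at most $\frac18$ at
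the left end follows the arc. The same holds for a clean repelling arc and its right
end.
\end{thm}

The proof is by induction on the length. We isolate the treatment of a single pass,
since we will need it again later.

\begin{lemma}\label{fall:lem}
Fix a critical point and let $0<|s|\leq2\eps$. Let $-m$ and $n$ be good times with
$2\log(1/|s|)\leq m,n\leq|s|^{-1/15}$, and assume Theorem~\ref{follow:thm} for arcs
of length at most $1.01n$. Then an orbit in the leaf $s$ with $|u|\leq W$ on
$[-m,-1]$ reaches time $n$, satisfies $|u|\leq W+1$ on $[1,n]$, and has
$|u(n)+\frac12\sgn s|\leq\frac18$.
\end{lemma}

\begin{proof}
Suppose $s>0$, the other case being symmetric. Let $v$ and $w$ be the orbits in the
same leaf with $v(n)=-\frac38$ and $w(1)=-\frac58$. The arc $[n-1,n]$ of the
repelling track $u=0$ is free, so $|v|\leq\frac38$ there and $|v(n-1)|\leq\frac18$.
The arc $[1,n-1]$ is clean, so $v$ follows it. Likewise $w$ follows the clean arc
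$[1,n]$ of the attracting track $u=-\frac12$.

Proposition~\ref{stable:prop} gives $|v(1)-\alpha^+|\leq Cs$ and
$|u(-1)-\alpha^-|\leq Cs$. Since $X$ is balanced, Proposition~\ref{pass:prop} yields
$$w(1)\leq u(1)\leq\alpha^++Cs-cs/\eps<v(1).$$
So $w\leq u<v$ on $[1,n]$. This gives the bound on $[1,n]$, and also
$-\frac58\leq u(n)\leq-\frac38$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{follow:thm}]
Let $I$ be clean, and assume the result for all arcs, of both kinds, that are shorter
than $I$ by at least $1$. By Remark~\ref{reverse:rem} we can suppose that $I$ is
attracting. If $I$ has no pass it is free, and Lemma~\ref{free:lem}(ii) applies.

Otherwise take a pass of $I$ of least depth $d$, say at $P$ with offset $s$, and let
$\ell=\ell(d)$. Choose good times $-m$ and $n$ for $P$ with $m,n\in[\ell/4,\ell/2]$.
The interval $[-m,n]$ lies in the shadow of the pass, hence in $I$. The other passes
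of $I$ have depth at least $d$, so they are moderate. By Lemma~\ref{good:lem}(iii),
the parts $I^-=I\cap\{t\leq-1\}$ and $I^+=I\cap\{t\geq n\}$ are clean.

By induction the orbit follows $I^-$, so $|u|\leq W$ on $[-m,-1]$.
Lemma~\ref{fall:lem} then shows that its absolute deviation is at most $\frac18$ at
time $n$, and by induction it follows $I^+$. On $[-1,n]$, by
Proposition~\ref{pass:prop} and Lemmas~\ref{fall:lem} and~\ref{good:lem}(i), the
absolute deviation is at most $2+2\log\log(\ell^2)\leq\frac12\log\ell\leq\beta_I$.
\end{proof}

\section{Minimality of balanced fields}

We can now state and prove our main result. Here $\eps$ and $X$ are fixed.

\begin{thm}\label{main:thm}
For small enough $\eps$ the flow of every balanced field is minimal. In particular,
the mapping torus of a hyperbolic matrix in ${\rm GL}(2,\Z)$ with a positive
eigenvalue carries a real-analytic minimal flow.
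\end{thm}

The second assertion follows from the first and Proposition~\ref{balanced:prop}. To
prove the first, let $Z\subset M$ be closed, invariant and non-empty, and identify it
with its preimage in $\R^3$. We show in turn that $Z$ meets $L$, that it contains
$L$, and that it is the whole of $M$.

\subsection{Reaching the binding}

\begin{prop}\label{meets:prop}
The set $Z$ meets $L$.
\end{prop}

\begin{proof}
Suppose that the minimum $d_0$ of $r$ on $Z$ is positive. If $d_0\geq\eps/2$, then
$X\Theta=-\sin2\pi\Theta+O(\sqrt\eps)$ on $Z$. So a forward orbit in $Z$ has bounded
deviation from a track, and it runs along the whole right half of that track. This
half ends on an axis or is dense in its page. In both cases $r$ takes arbitrarily
small values on the orbit, a contradiction.

Let then $d_0<\eps/2$, and take the orbit through a point of $Z$ where $r=d_0$, near
an axis $\omega$. It does not lie in the leaf of $\omega$, since otherwise it would
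cross $\omega$. One unit of flow time later it lies between two consecutive attracting
tracks $\gamma_1$ and $\gamma_2$, both of depth at most $1.01d_0$ at $\omega$. Let
$\omega'$ be the first axis after $\omega$ at which $\gamma_1$ has depth at most
$d_0/2$. It exists by Proposition~\ref{crossing:prop}.

A pass of $\gamma_1$ or $\gamma_2$ strictly between $\omega$ and $\omega'$ has depth
$d\geq0.49d_0$. By Proposition~\ref{separation:prop} its distance from the passes at
$\omega$ and $\omega'$ is at least $(3d)^{-1/2}\geq\ell(d)+2$. So the arcs of
$\gamma_1$ and $\gamma_2$ from our point to one unit before $\omega'$ are clean. Our
orbit is trapped between two orbits that follow them, so one unit before $\omega'$ its
absolute deviation from $\gamma_1$ is at most $\frac98$. By Lemma~\ref{free:lem}(i) it
then crosses the plane $x=x_{\omega'}$ at a point where $r\leq0.51d_0$, a
contradiction.
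\end{proof}

\begin{prop}\label{long:prop}
Possibly after reversing time, for every large $R$ there is an attracting arc of
length $R$ such that:
\begin{itemize}
\item Its passes have depth at least $R^{-3}$;
\item Their shadows miss its left end, and no pass is within $\frac12$ of this end;
\item Some orbit in $Z$ has absolute deviation at most $\frac18$ at its left end.
\end{itemize}
\end{prop}

\begin{proof}
Take an orbit in $Z$ crossing an axis. One unit of flow time later it lies between the
tracks $u=\pm\frac12$ of the leaf $s=0$ of some critical point. By
Lemma~\ref{good:lem}(iii) and Theorem~\ref{follow:thm} it is trapped between orbits
following these tracks, so $|u(T)|\leq\frac58$ at every good time $T\geq2$. Recall
that a pass at time $t>0$ of one of the tracks $u=0,\pm\frac12$ has depth at least
$0.99\,t^{-2}$.

If $|u(T)|\geq\frac18$ for some good $T\geq2$, then by Lemma~\ref{free:lem}(ii) at
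time $T+1$ the orbit is within $\frac18$ of one of the tracks $u=\pm\frac12$. We take
the arcs of this track starting at $T+1$. Otherwise, for each $R$ we choose a good
$T\in[2R,4R]$, take the arc $[T-R,T]$ of the critical curve, and reverse time.
\end{proof}

Reversing time does not affect what we have to prove, so we assume that the conclusion
of Proposition~\ref{long:prop} holds as it stands.

\subsection{Aiming at a point of the binding}
Fix a critical point $P$. We will see that an orbit can be sent close to any point of
$L$ by prescribing the offset with which it passes at $P$.

\begin{prop}\label{aim:prop}
Let $V$ be an open subset of $M$ meeting $L$. For some arbitrarily large $T$ there are
a good time $-m$ for $P$ with $T^2\leq m\leq2T^2$, and an interval
$J\subset[-e^{-T/20},e^{-T/20}]$ of length $\exp(-T^{7/4})$, such that every orbit in a
leaf $s\in J$ with $|u|\leq W$ on $[-m,-1]$ meets $V$.
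\end{prop}

\begin{proof}
For a critical point $P'$ let $q(P')$ be the point where the orbit with $s=0$ and
$u(-1)=\alpha^-$, in the coordinates of $P'$, crosses the axis. It is at bounded
distance from $P'$. So we can find a point $q$ of an axis that projects into $V$ and
lies strictly between $q(P_1)$ and $q(P_2)$, where $P_1$ and $P_2$ are consecutive
critical points of that axis, with $P_1$ the lower one. Let $\Pi$ be the plane
$x={\rm const}$ containing this axis.

Let $\gamma_1(s)$ and $\gamma_2(s)$ be the tracks $u=-\frac12$ and $u=\frac12$ to the
right of $P$ in the leaf $s$. For small $\rho$, apply Proposition~\ref{crossing:prop}
to $\gamma_1(0)$ and to the arc of cross-track given by $t=-1$, $u=0$,
$\rho\leq s\leq2\rho$ in the coordinates of $P_1$. After moving $P_1,P_2,q,\Pi$ by an
element of $\Gamma$, we find that $\gamma_1(0)$ has a pass at $P_1$ with offset in
$[\rho,2\rho]$. Its time $T$, measured from $P$, satisfies
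$\rho^{-1/3}\leq T\leq C\rho^{-2}$, the lower bound coming from
Proposition~\ref{separation:prop}. We will let $\rho$ tend to $0$. Put
$\delta=e^{-T/20}$, and choose good times $-m$ and $n$ for $P$ with $m\in[T^2,2T^2]$
and $n\in[T/4,T/2]$.

Let $|s|\leq\delta$, and note that $2T^2\leq\delta^{-1/15}$. For $i=1,2$ the track
$\gamma_i(s)$ has a pass at $P_i$ with offset in $[\rho/2,3\rho]$. Let $I_i(s)$ be its
arc from the time $1$ of $P$ to the time $-1$ of $P_i$. The passes of this arc have
depth at least $T^{-2}/2\geq c\rho^4$, so they are moderate both for $P$ and for
$P_i$. Hence $I_i(s)$ is clean, and so is its part $I'_i(s)$ after time $n$.

Choose a good time $-m_i$ for $P_i$ with $\log^2\rho\leq m_i\leq2\log^2\rho$, which is
much less than $T$. In the coordinates of $P_i$, an orbit following $I_i(s)$ or
$I_i'(s)$ has $|u|\leq W$ on $[-m_i,-1]$. By Proposition~\ref{stable:prop} it has
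$u(-1)=\alpha^-+O(\rho)$. Therefore:
\begin{itemize}
\item[$(*)$] Such an orbit crosses $\Pi$ at a point whose distance from $q(P_i)$ tends
to $0$ with $\rho$, uniformly in $s$.
\end{itemize}

We return to the coordinates of $P$. For $|s|\leq\delta$ let $o_s$ be the orbit in the
leaf $s$ with $u(-m)=0$. It follows the clean arc $[-m,-1]$, so $|u(1)|\leq\frac58$ by
Proposition~\ref{pass:prop}. It is thus trapped between the orbits with
$u(1)=\mp\frac58$, which follow $I_1(s)$ and $I_2(s)$. So it crosses $\Pi$ at a point
$e(s)$, which depends continuously on $s$ and is at distance $O(\rho)$ from the axis.
On the way $|u|\leq C\log\log T$ by Lemma~\ref{good:lem}(i), so the flow time from
$t=-1$ to $e(s)$ is at most $T^{3/2}$.

By Lemma~\ref{fall:lem} and Theorem~\ref{follow:thm}, the orbit $o_\delta$ follows
$I'_1(\delta)$ and the orbit $o_{-\delta}$ follows $I'_2(-\delta)$. By $(*)$, for small
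$\rho$ the height of $q$ is between those of $e(\delta)$ and $e(-\delta)$. So for some
$s_*$ the point $e(s_*)$ has the same height as $q$, and it is within $O(\rho)$ of $q$.

Let $J\subset[-\delta,\delta]$ be an interval of length $\exp(-T^{7/4})$ containing
$s_*$. By Proposition~\ref{stable:prop}, at time $-1$ an orbit as in the statement is
within $C\exp(-T^{7/4})$ of $o_{s_*}$. In flow time $T^{3/2}$ distances grow by a factor
at most $\exp(KT^{3/2})$, where $K$ depends on $X$ only. So the orbit comes within a
distance of $q$ that tends to $0$ with $\rho$.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{contains:prop}
The set $Z$ contains $L$.
\end{prop}

\begin{proof}
Let $V$ be an open set meeting $L$. Take $T,m,J$ from Proposition~\ref{aim:prop}, with
$T$ large, and take the arc of Proposition~\ref{long:prop} with $R=12C_1|J|^{-2}$. By
Proposition~\ref{crossing:prop}, after a translation by $\Gamma$ its middle third meets
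the arc of cross-track $t=-1$, $u=0$, $s\in J$ of $P$. Let $I$ be the part of the arc
up to such a point, and let $s\in J$ be its leaf. The length of $I$ is much larger than
$m$. Its passes have depth at least
$$R^{-3}=c\exp(-6T^{7/4})\geq\exp(-e^{T/600})\geq\exp(-|s|^{-1/30}),$$
so they are moderate for $P$. Hence $I$ is clean, and $\beta_I\leq W$ on $[-m,-1]$. By
Theorem~\ref{follow:thm} an orbit in $Z$ follows $I$, and by
Proposition~\ref{aim:prop} it meets $V$. Since $Z$ is closed, it contains $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:thm}]
In the coordinates of $P$ consider the half-leaf $s=0$, $x>0$, and let $o$ be the orbit
in it with $u(1)=\frac12$. By Lemma~\ref{free:lem}(i) it issues from the axis. By
Theorem~\ref{follow:thm} it satisfies $|u-\frac12|\leq W$ for all $t\geq1$. So along $o$
the function $e^z/x$ tends to $\infty$ as $x\to0$, and to $0$ as $x\to\infty$.

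The element $(x,s,z)\mapsto(e^{ph}x,e^{-ph}s,z+ph)$ of $\Gamma$ preserves $X$, the axis,
the half-leaf and the function $e^z/x$. Therefore every point of the half-leaf lies
between two images of $o$ under powers of this element, and its own orbit also issues
from the axis. By Proposition~\ref{contains:prop} the half-leaf is contained in $Z$. It
meets each torus fibre of $M$ in half-lines of irrational slope, so it is dense, and
$Z=M$.
\end{proof}

\begin{rem}
The flows of Theorem~\ref{main:thm} are not uniquely ergodic. At good times the orbit
$o$ of the last proof lies in the closed set where $r\geq\eps/2$ and $\Theta$ is within
$\frac18$ of $0\in\R/\Z$. By Lemma~\ref{good:lem}(ii) the bad times account for a
fraction $O(\eps^{1/3})$ of its flow time. So some invariant probability measure gives
this set mass greater than $\frac12$. Reversing time, another one does the same for the
disjoint set where $\Theta$ is within $\frac18$ of $\frac12$. We also point out that the
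positive eigenvalue is needed to define $U$ on $M$. Our construction therefore says
nothing about the remaining hyperbolic torus bundles, those with $\det A=1$ and trace
less than $-2$.
\end{rem}

\end{document}
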